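\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\newcommand{\Hn}{\mathcal{H}^n}
\newcommand{\A}{\mathfrak{A}}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{defi}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}

\begin{document}

\title{Plateau's laws for least area minimal cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A. Song proved that in a closed $(n+1)$-manifold with $2\leq n\leq 6$, a least area closed minimal hypersurface is embedded. We solve the least area problem among all stationary cycles of codimension one, with coefficients in any abelian group and with no regularity assumed. A minimizer exists, and it is either an embedded minimal hypersurface of index at most one or a locally area minimizing soap film. In particular it obeys Plateau's laws.

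Both cases occur. In a simply connected manifold of positive Ricci curvature, only the first does. For an arbitrary metric, a minimal partition has at least $3/4$ of the area of the smallest minimal hypersurface, and this constant is sharp.
\end{abstract}

\maketitle

\section*{}

Throughout, $(M^{n+1},g)$ is a closed connected Riemannian manifold and $2\leq n\leq 6$. Song \cite{Song} showed that among the closed immersed minimal hypersurfaces of $M$ there is one of least area, and that every such minimizer is embedded. We write $\A$ for this least area. His theorem is the counterpart of a result of Calabi and Cao \cite{CC} on shortest closed geodesics in convex surfaces. It came after work of Marques and Neves \cite{MNrigid}, Zhou \cite{Zhou}, and Mazet and Rosenberg \cite{MR}, who minimized area among embedded minimal hypersurfaces.

In these papers all competitors are smooth. A general critical point of the area is only a stationary varifold, and it can have junctions, multiplicities and worse singularities. Even for integral varifolds in Euclidean space, the bound $n-1$ on the dimension of the singular set has only just been announced \cite{OAI}; see \cite{DHLS} for recent singular examples. We ask what the least area object looks like when such competitors are admitted.

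Call an $n$-varifold $V$ in $M$ \emph{admissible} if it is nonzero, stationary, and has density at least $1$ at $\|V\|$-almost every point. Its \emph{area} is $\|V\|(M)$. If $K$ is its support, the components of $M\setminus K$ are called \emph{chambers}.

\begin{defi}
An admissible varifold with support $K$ is a \emph{minimal cycle} if there are an abelian group $G$, a cover of $M$ by convex balls $B_\alpha$, and locally constant functions $u_\alpha:B_\alpha\setminus K\to G$ such that
\begin{enumerate}[label=(\alph*)]
\item $u_\alpha-u_\beta$ is constant on $(B_\alpha\cap B_\beta)\setminus K$,
\item $\Hn$-almost every point of $K\cap B_\alpha$ lies in the reduced boundary of a level set of $u_\alpha$.
\end{enumerate}
It is a \emph{minimal partition} if $\Hn$-almost every point of $K$ lies in the reduced boundary of a chamber.
\end{defi}

A minimal partition is a minimal cycle: take for $G$ the free abelian group on the chambers. An immersed minimal hypersurface is a minimal cycle with $G=\mathbb{Z}_2$. When $M$ is orientable, stationary integral cycles and stationary cycles modulo $p$ are further examples. A minimal partition may have infinitely many chambers, and the densities need not be integers.

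\begin{theo}\label{main}
There exists a minimal cycle of least area in $M$. Any such cycle has multiplicity one, and its support is one of the following:
\begin{enumerate}[label=(\roman*)]
\item a connected smooth embedded minimal hypersurface of index at most one,
\item the interface of a partition of $M$ into three nonempty sets which minimizes area among all $L^1$-close partitions,
\item an area minimizer in a nonzero class of $H^1(M;\mathbb{Z}_p)$, where $p$ is an odd prime.
\end{enumerate}
In particular it obeys Plateau's laws.
\end{theo}

Plateau's laws are recalled in Theorem \ref{plateau}, and the meaning of (iii) is given in Proposition \ref{essential}. For example, in a simply connected three-manifold, a least area minimal cycle is either a smooth surface or a union of smooth surfaces meeting in threes, at $120^\circ$, along disjoint closed curves.

We show that (ii) and (iii) do occur, so Song's conclusion fails for cycles in general. As in the theorem of Calabi and Cao, positive curvature restores it.

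\begin{theo}\label{ricci}
Suppose that $\Ric>0$. Then every minimal partition has area at least $\A$, with equality only if it is a smooth embedded hypersurface with multiplicity one. If $H_1(M;\mathbb{Z})$ has no odd torsion, the same holds for every minimal cycle.
\end{theo}

With no curvature assumption, junctions can save at most a quarter of the area.

\begin{theo}\label{sharp}
Every minimal partition has area at least $\frac34\A$. For each $n$, the constant $\frac34$ cannot be improved. Every admissible varifold has area at least $\frac12\A$.
\end{theo}

Song's proof starts from a non-embedded hypersurface and builds a sweepout whose largest slice is that hypersurface. This requires a two-colouring of the chambers, and barriers adapted to the sheets of an immersion. Neither is available here, and the examples show that such a sweepout need not exist. Instead we use min-max theory to divide the sets of perimeter less than $\A$ into \emph{small} and \emph{large} ones. We then minimize area among partitions of $M$ into three small sets. The division into small and large sets is a continuous version of a tangle in the sense of Robertson and Seymour \cite{RS}. In dimension $n=1$, partitions into three discs were used to find short closed geodesics by Nabutovsky and Rotman \cite{NR} and by Sabourau \cite{Sab}.

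Our results have two limitations. For admissible varifolds that are not cycles we prove only the last assertion of Theorem \ref{sharp}, and we do not know whether Theorem \ref{ricci} holds for them. Also, the method belongs to codimension one. It leaves open the regularity of min-max varifolds in higher codimension, discussed in \cite{ChZ}.

Section \ref{prel} collects the results we quote, introduces small and large sets, and outlines the argument. Theorem \ref{main} is proved in Section \ref{proof}, Theorem \ref{ricci} in Section \ref{secricci} and Theorem \ref{sharp} in Section \ref{secsharp}. Three technical claims are proved in the Appendix.

\section{Preliminaries}\label{prel}

Subsets of $M$ of finite perimeter are considered up to null sets, with the $L^1$ distance $|E\triangle F|$, where $|\cdot|$ is the volume. We write $P(E)$ for the perimeter and $\partial^*E$ for the reduced boundary. The perimeter is lower semicontinuous, each set $\{P\leq a\}$ is compact, and
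\begin{equation}\label{submod}
P(E\cap F)+P(E\cup F)\leq P(E)+P(F).
\end{equation}

\subsection{} \textbf{Stationary varifolds and partitions}

Let $V$ be admissible, with support $K$, and put $d=\operatorname{dist}(\cdot,K)$. By Allard's theory \cite{All}, $V$ is rectifiable, its density is at least $1$ at every point of $K$, and $\|V\|(B_r(x))\geq cr^n$ for $x\in K$ and $r\leq1$. Hence $\Hn(K)\leq\|V\|(M)$, with equality exactly when $V$ has multiplicity one. A sequence of admissible varifolds with bounded area has a subsequence converging to an admissible varifold, and the supports converge in the Hausdorff distance.

Since $\Hn(K)<\infty$, every union of chambers has finite perimeter. By \cite[Theorem 4.17]{AFP}, almost every point of $K$ is either a point of density one of a chamber, or lies in the reduced boundary of exactly two chambers. So for a minimal partition with chambers $c_1,c_2,\dots$,
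\begin{equation}\label{sum}
\sum_i P(c_i)=2\Hn(K).
\end{equation}

The lower bound on $\|V\|(B_r(x))$ implies that the Minkowski content of $K$ is $\Hn(K)$. This is \cite[Theorem 2.104]{AFP}, applied in small charts. By the coarea formula there are then $t_j\downarrow0$ with
\begin{equation}\label{mink}
\limsup_{j\to\infty} P(\{d>t_j\})\leq 2\Hn(K).
\end{equation}

The \emph{interface} of a finite partition $(A_1,\dots,A_m)$ is $\bigcup_i\partial^*A_i$, and its \emph{area} is $\frac12\sum_i P(A_i)$. Suppose that the partition minimizes area among modifications in small balls. Then its interface is a stationary varifold of multiplicity one. The support of this varifold differs from the interface by an $\Hn$-null set, and we identify the two. Off the support, the label $i$ is locally constant. A nonempty interface of this kind is therefore a minimal cycle.

The following regularity theorem is due to Almgren \cite{Alm}, Taylor \cite{Tay}, Kinderlehrer, Nirenberg and Spruck \cite{KNS}, and Colombo, Edelen and Spolaor \cite{CES}. See \cite{MilN} for the Riemannian setting. Here $\mathbf{Y}\subset\mathbb{R}^2$ consists of three rays at $120^\circ$, and $\mathbf{T}\subset\mathbb{R}^3$ is the cone over the edges of a regular tetrahedron.

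\begin{theo}[Plateau's laws]\label{plateau}
Let $K$ be the interface of a finite partition of an open subset of $M$ which minimizes area among modifications in small balls. There is a closed set $Z\subset K$ of dimension at most $n-3$, empty if $n=2$, such that near each point of $K\setminus Z$ the set $K$ is $C^{1,\alpha}$ diffeomorphic to a hyperplane, to $\mathbf{Y}\times\mathbb{R}^{n-1}$, or to $\mathbf{T}\times\mathbb{R}^{n-2}$. Near points of the second kind, the junction is smooth, the three sheets are smooth up to it, and they meet at $120^\circ$.
\end{theo}

The four regions around a $\mathbf{T}$-point are pairwise adjacent, so such points do not occur in a partition into three sets. For a partition into two sets the interface is a smooth embedded hypersurface, because $n\leq6$.

\subsection{} \textbf{Min-max theory and stable hypersurfaces}

We use the theorem of Almgren, Pitts, Schoen and Simon in the following form.

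\begin{theo}\label{AP}
Suppose that for every $\epsilon>0$ there are sets $\varnothing=E_0,E_1,\dots,E_k=M$ with
$$|E_i\triangle E_{i+1}|\leq\epsilon,\qquad P(E_i\triangle E_{i+1})\leq\epsilon,\qquad P(E_i)\leq a+\epsilon.$$
Then $\A\leq a$.
\end{theo}

Indeed, the boundaries of the $E_i$ form discrete sweepouts modulo $2$, of fineness $\epsilon$ in the mass norm, which represent the fundamental class. The width of that class is thus at most $a$, and it is the mass of an embedded minimal hypersurface with integer multiplicities. See \cite[Theorems 4.6, 4.10, 7.12]{Pitts}, \cite{SS}, and \cite[Sections 2 and 3]{MNinf} for coefficients in $\mathbb{Z}_2$.

We also need two results on stability.

\begin{theo}[Zhou--Zhu {\cite[Theorem 2.11]{ZZ}}]\label{cmc}
Let $\Sigma_j\subset M$ be closed embedded two-sided hypersurfaces of bounded area and constant mean curvature $\lambda_j\to0$. Suppose that they are stable, that is, $\int|\nabla f|^2-(|A|^2+\Ric(\nu,\nu))f^2\geq0$ for all $f$. Then a subsequence converges smoothly, with multiplicity, to an embedded minimal hypersurface.
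\end{theo}

A singular point of a varifold is \emph{classical} if, near it, the support is a finite union of embedded $C^{1,\alpha}$ hypersurfaces with boundary which meet only along a common boundary through that point.

\begin{theo}[Wickramasekera {\cite[Theorem 18.1]{Wic}}]\label{wic}
A stationary integral $n$-varifold in an open subset of $M$, with stable regular part and no classical singular point, has no singular point.
\end{theo}

\subsection{} \textbf{Small and large sets}

An \emph{$\epsilon$-chain} is a finite sequence of sets in which consecutive terms are at $L^1$ distance at most $\epsilon$. Write $E\sim_aF$ if there is $a'<a$ such that, for every $\epsilon>0$, some $\epsilon$-chain in $\{P\leq a'\}$ joins $E$ to $F$. This is an equivalence relation on $\{P<a\}$.

The next two claims are versions of Pitts's interpolation \cite[Chapter 3]{Pitts}. They are proved in the Appendix.\\

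\textbf{Claim 1:} There are $C_0,\delta_0>0$, depending only on $M$, such that if $|E\triangle F|\leq\delta\leq\delta_0$, then $E\sim_aF$ for every
$$a>\max\{P(E),P(F)\}+C_0\delta^{n/(n+1)}.$$

\textbf{Claim 2:} If $\varnothing\sim_aM$, then $a>\A$.

\begin{lemma}\label{classes}
Let $P(E)<a\leq\A$. Then exactly one of the relations $E\sim_a\varnothing$ and $E\sim_aM$ holds, and which one holds does not depend on $a$. We call $E$ \emph{small} in the first case and \emph{large} in the second. Moreover:
\begin{enumerate}[label=(\roman*)]
\item $E$ is small if and only if $M\setminus E$ is large,
\item for $a'<\A$, the small sets and the large sets are two disjoint compact subsets of $\{P\leq a'\}$,
\item if $E$ and $F$ are small and $P(E)+P(F)<\A$, then $E\cup F$ is small.
\end{enumerate}
\end{lemma}

\begin{proof}
By Claim 1, each class of $\sim_a$ is open and closed in $\{P\leq a'\}$ for every $a'<a$. So $P$ has a minimizer $F$ in the class of $E$, and $F$ minimizes $P$ among all $L^1$-close sets. Its boundary is a smooth embedded minimal hypersurface of area less than $\A$, hence is empty. Thus $F$ is $\varnothing$ or $M$.

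Both relations cannot hold, by Claim 2. Since $\sim_a$ implies $\sim_\A$, the alternative does not depend on $a$. Items (i) and (ii) follow.

For (iii), take $a=\A-P(F)>P(E)$. Then $E\sim_a\varnothing$. Taking the union of each term of a chain with $F$ gives $E\cup F\sim_\A F$.
\end{proof}

\subsection{} \textbf{Outline of the proof of Theorem \ref{main}}

Let $K$ be the support of a minimal cycle with $\Hn(K)\leq\A$. If $K$ carries homology, we minimize area in a class with coefficients in $\mathbb{Z}_p$. Otherwise $K$ is a minimal partition.

The main step is that $K$ is a barrier, however singular it is: a set of perimeter less than $\A$ which stays away from $K$ is small (Proposition \ref{barrier}). It follows that a chamber of perimeter less than $\A$ is small.

If all unions of chambers have perimeter less than $\A$, we group the chambers into three small sets. Smallness is an open and closed condition, so minimizing area among such triples gives a local minimizer with no constraint (Proposition \ref{triple}).

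In the remaining case $K$ bounds a set of perimeter exactly $\A$. A junction, or two disjoint unstable regions, would then let us pass from a small set to a large one below the level $\A$. So Theorem \ref{wic} applies (Proposition \ref{embedded}).

\section{Proof of Theorem \ref{main}}\label{proof}

Fix $\kappa>0$ with $\Ric\geq-\kappa$. The following claim is proved in the Appendix.\\

\textbf{Claim 3:} Let $K$ be the support of an admissible varifold and $d=\operatorname{dist}(\cdot,K)$. If $F$ has finite perimeter and lies at positive distance from $K$, then for every $s>0$,
$$P(F\cap\{d>s\})\leq P(F)+\kappa s\,|F\cap\{d\leq s\}|.$$

\begin{prop}\label{barrier}
Let $K$ be the support of an admissible varifold. Every set $E$ at positive distance from $K$ with $P(E)<\A$ is small.
\end{prop}

\begin{proof}
Suppose that $E$ is large, and fix $a$ with $P(E)<a<\A$. Let $\lambda>0$ be so small that $P(E)+\lambda|M|\leq a$. Choose $t>0$ with $E\subset\{d\geq t\}$ and $2\kappa t<\lambda$. Put
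$$\mathcal{P}_\lambda(F)=P(F)+\lambda|F|.$$

By Lemma \ref{classes} (ii), $\mathcal{P}_\lambda$ has a minimizer $F$ among the large sets contained in $\{d\geq t\}$ with perimeter at most $a$. We have $\mathcal{P}_\lambda(F)\leq a$. If $F'$ is $L^1$-close to $F$ and $\mathcal{P}_\lambda(F')\leq\mathcal{P}_\lambda(F)$, then $P(F')\leq a$, so $F'$ is large too. Hence $F$ minimizes $\mathcal{P}_\lambda$ among all $L^1$-close subsets of $\{d\geq t\}$.

Take $s\in(t,2t)$ close to $t$. Then $F\cap\{d>s\}$ is $L^1$-close to $F$, and Claim 3 gives
$$\mathcal{P}_\lambda(F\cap\{d>s\})\leq\mathcal{P}_\lambda(F)-(\lambda-\kappa s)\,|F\cap\{d\leq s\}|.$$
So $F\subset\{d>s\}$, and the obstacle is not touched. Therefore $\partial F$ is a smooth embedded stable hypersurface, with constant mean curvature of absolute value $\lambda$ and area at most $a$. It is nonempty: $F\neq\varnothing$ because $F$ is large, and $F\neq M$ because $F$ avoids a neighborhood of $K$.

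Let $\lambda\to0$. Theorem \ref{cmc} gives an embedded minimal hypersurface of area at most $a<\A$, a contradiction.
\end{proof}

\begin{coro}\label{subsets}
Let $K$ be the support of a minimal partition, and let $U=\bigcup_{i\in I}c_i$ be a union of chambers with $P(U)=\sum_{i\in I}P(c_i)$. Every $E\subset U$ with $P(E)<\A$ is small.
\end{coro}

\begin{proof}
Let $t_j$ be as in (\ref{mink}), and put $U_j=U\cap\{d>t_j\}$. The sets $c_i\cap\{d>t_j\}$ have disjoint closures, so their perimeters add up to $P(\{d>t_j\})$. They converge to $c_i$ as $j\to\infty$. By lower semicontinuity, Fatou's lemma, (\ref{mink}) and (\ref{sum}),
$$\limsup_j P(U_j)\leq2\Hn(K)-\sum_{i\notin I}P(c_i)=P(U).$$
Since $E\cup U_j\to U$, inequality (\ref{submod}) gives
$$\limsup_jP(E\cap U_j)\leq P(E)+\limsup_jP(U_j)-\liminf_jP(E\cup U_j)\leq P(E).$$
For large $j$ the set $E\cap U_j$ is small, by Proposition \ref{barrier}. These sets converge to $E$, so $E$ is small by Lemma \ref{classes} (ii).
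\end{proof}

A \emph{balanced triple} is a partition of $M$ into three small sets with area at most $\A$. None of the three is empty, since the complement of a small set is large. Let $\mathfrak{Y}$ be the infimum of the areas of balanced triples, with $\mathfrak{Y}=\infty$ if there are none.

\begin{prop}\label{triple}
\begin{enumerate}[label=(\roman*)]
\item If $\mathfrak{Y}<\infty$, some balanced triple has area $\mathfrak{Y}$. Every such triple minimizes area among all $L^1$-close partitions into three sets.
\item Let $K$ be the support of a minimal partition with $\Hn(K)\leq\A$. Suppose that every union of chambers has perimeter less than $\A$. Then $K$ contains the interface of a balanced triple.
\end{enumerate}
\end{prop}

\begin{proof}
(i) If $\mathfrak{Y}=\A$, every balanced triple has area $\mathfrak{Y}$. If $\mathfrak{Y}<\A$, note that the perimeter of each set in a partition is at most the area of the partition. The sets of a minimizing sequence therefore eventually lie in some $\{P\leq a'\}$ with $a'<\A$. By Lemma \ref{classes} (ii), a subsequence converges to a balanced triple of area $\mathfrak{Y}$.

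Let $(A_1,A_2,A_3)$ be a balanced triple of area $\mathfrak{Y}$. Suppose that partitions $(A_1^j,A_2^j,A_3^j)$ of area less than $\mathfrak{Y}$ converge to it. Each of the three perimeters is lower semicontinuous and their sum is less than $2\mathfrak{Y}$, so $P(A_i^j)\to P(A_i)<\A$ for each $i$. By Lemma \ref{classes} (ii), the $A_i^j$ are small for large $j$. This contradicts the definition of $\mathfrak{Y}$.

(ii) Each chamber is small, by Corollary \ref{subsets}. Put $U_k=c_1\cup\dots\cup c_k$. Either $U_k=M$ for some $k$, or $U_k\to M$ and $P(U_k)\leq\sum_{i>k}P(c_i)\to0$. In both cases some $U_k$ is large. Let $k\geq2$ be the first such index. Then $(U_{k-1},c_k,M\setminus U_k)$ is a partition into three small sets whose interface lies in $K$.
\end{proof}

The next proof uses Pitts's idea \cite{Pitts} that deformations in disjoint regions can be carried out one after the other.

\begin{prop}\label{embedded}
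Let $V$ be a minimal partition with area at most $\A$ and support $K$. Suppose that a union of chambers $U$ has $P(U)\geq\A$. Then $V$ has area $\A$ and multiplicity one, and $K$ is a connected smooth embedded minimal hypersurface of index at most one.
\end{prop}

\begin{proof}
Since $\A\leq P(U)\leq\Hn(K)\leq\|V\|(M)\leq\A$, all these numbers are equal. So $V$ has multiplicity one. Moreover, almost every point of $K$ lies between a chamber in $U$ and a chamber in the union $U'$ of the other chambers. Corollary \ref{subsets} thus applies to both $U$ and $U'$. It shows that, among sets of perimeter less than $\A$, subsets of $U$ are small and sets containing $U$ are large. Hence:
\begin{equation}\label{nopath}
\text{there are no sets } E^-\subset U\subset E^+ \text{ with } E^-\sim_\A E^+.
\end{equation}

\emph{Step 1: the regular part of $K$ does not contain two disjoint unstable regions.} Along the regular part, $U$ lies on one side and $U'$ on the other. Let $\nu$ be the unit normal pointing out of $U$.

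Suppose that $f_1,f_2$ are functions with disjoint compact supports in the regular part, each with negative second variation. After taking absolute values and smoothing, we may assume that they are smooth and nonnegative. Let $U_{s,t}$ be obtained from $U$ by displacing its boundary by $(sf_1+tf_2)\nu$. For small $\epsilon$, we have $P(U_{s,t})<\A$ at every point of $[-\epsilon,\epsilon]^2$ other than the origin. The segment from $(-\epsilon,0)$ to $(0,\epsilon)$ then contradicts (\ref{nopath}).

\emph{Step 2: there is no classical singular point.} Suppose that $x$ is one, with $m$ sheets meeting along $\Gamma$. Since $V$ is stationary with multiplicity one and $x$ is singular, $m\geq3$. The $m$ sectors between the sheets lie alternately in $U$ and $U'$, so at least two lie in each. By the Hopf boundary lemma in $C^{1,\alpha}$ domains \cite{FG}, every sector has a positive angle at $x$. The angles add up to $2\pi$. Hence one sector of $U$ and one sector of $U'$ have angle less than $\pi$.

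In a Euclidean wedge of angle less than $\pi$, one can decrease the perimeter by cutting off a bounded piece along the edge. The sheets are $C^1$ up to $\Gamma$, so we can rescale and transplant this cut. We obtain $c>0$ such that, for all $y\in\Gamma$ near $x$ and all small $r$, there are sets $R_y^-\subset U$ and $R_y^+\subset U'$, compactly contained in $B_r(y)$, with
$$P(U\setminus R_y^-)\leq\A-cr^n,\qquad P(U\cup R_y^+)\leq\A-cr^n.$$

Because $\dim\Gamma=n-1\geq1$, we can choose $2k$ distinct such points $y_1,\dots,y_k,z_1,\dots,z_k$, for any $k$. Take $r$ so small that the $2k$ balls are disjoint. Start from $E^-=U\setminus\bigcup_iR_{y_i}^-$. Add the sets $R_{z_i}^+$ one at a time, and then put back the sets $R_{y_i}^-$ one at a time. We end at $E^+=U\cup\bigcup_iR_{z_i}^+$.

At each stage at least $k$ modifications are in place, so the perimeter is at most $\A-kcr^n$. Consecutive sets are at $L^1$ distance at most $Cr^{n+1}$. By Claim 1, they can be joined by arbitrarily fine chains at an extra cost of at most $C'r^n$ in perimeter, where $C'$ does not depend on $k$ or $r$. For $k>C'/c$ this contradicts (\ref{nopath}).

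\emph{Step 3: conclusion.} Let $x$ be a singular point. A function with compact support in the regular part vanishes near $x$. So if the regular part were unstable in every ball around $x$, it would contain two disjoint unstable regions. It is therefore stable in some ball around $x$, and Theorem \ref{wic} gives a contradiction. Thus $K$ is smooth and embedded.

Each component of $K$ has area at least $\A$, so $K$ is connected. If its index were at least two, a second eigenfunction of the Jacobi operator would change sign and have a negative eigenvalue. Truncations of its positive and negative parts would then contradict Step 1.
\end{proof}

We turn to cycles that carry homology. Let $H_K\subset H_1(M;\mathbb{Z})$ be the subgroup generated by the loops in $M\setminus K$. Say that $K$ is \emph{essential} if $H_K\neq H_1(M;\mathbb{Z})$.

\begin{lemma}\label{dicho}
A minimal cycle whose support is not essential is a minimal partition.
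\end{lemma}

\begin{proof}
The constants $u_\alpha-u_\beta$ form a \v{C}ech cocycle, and so define a homomorphism $H_1(M;\mathbb{Z})\to G$. On $M\setminus K$ this cocycle is the coboundary of the locally constant functions $u_\alpha$. Hence the homomorphism vanishes on $H_K$, and so it is zero. After adding constants, the $u_\alpha$ glue to a function that is constant on each chamber. By condition (b), almost no point of $K$ is a point of density one of a chamber.
\end{proof}

Let $p$ be prime and let $\rho\in H^1(M;\mathbb{Z}_p)$ be nonzero. It defines a connected $\mathbb{Z}_p$-cover $\hat M\to M$. A \emph{fundamental domain} is a set $D\subset\hat M$ of finite perimeter whose $p$ translates partition $\hat M$. The interface of this partition projects to a subset of $M$ of area $\frac12P(D)$, which we call a \emph{representative} of $\rho$.

\begin{prop}\label{essential}
\begin{enumerate}[label=(\roman*)]
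\item Each such class $\rho$ has a representative of least area, called an \emph{area minimizer} in $\rho$. It is a minimal cycle satisfying the conclusion of Theorem \ref{plateau}. For $p=2$ it is a smooth embedded stable minimal hypersurface.
\item If the support $K$ of an admissible varifold is essential, it contains a representative of some such class.
\item If there are such classes, the infimum $\mathfrak{Z}$ of the areas of their representatives, over all $p$ and $\rho$, is attained.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Fundamental domains form a closed set in $L^1$, so one of them has least perimeter. This perimeter is positive because $\hat M$ is connected. Any modification of the partition in a small ball of $\hat M$ extends equivariantly. So the partition minimizes area in small balls, and Section \ref{prel} applies. The labels in $\mathbb{Z}_p$ provide the functions $u_\alpha$.

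(ii) The quotient $H_1(M;\mathbb{Z})/H_K$ is nonzero and finitely generated, so it maps onto some $\mathbb{Z}_p$. Each chamber lifts homeomorphically to the corresponding cover. Choose one lift of each chamber, and let $D$ be their union.

(iii) Take area minimizers $K_j$ whose areas tend to $\mathfrak{Z}$. They are essential, since the corresponding cover is trivial over $M\setminus K_j$. A subsequence converges to an admissible varifold of area $\mathfrak{Z}$, with support $K$. The group $H_K$ is generated by finitely many loops in $M\setminus K$, and these avoid $K_j$ for large $j$. So $H_K\subset H_{K_j}$, and $K$ is essential. Now apply (ii).
\end{proof}

We put $\mathfrak{Z}=\infty$ if $H_1(M;\mathbb{Z})=0$.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathfrak{M}=\min\{\A,\mathfrak{Y},\mathfrak{Z}\}$. By \cite[Theorem 1]{Song} and Propositions \ref{triple} and \ref{essential}, some minimal cycle has area $\mathfrak{M}$. Let $V$ be any minimal cycle of area at most $\mathfrak{M}$, with support $K$. We show that its area is $\mathfrak{M}$ and that it has the stated form.

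Suppose that $K$ is essential. It contains a representative of some class $\rho$, so
$$\mathfrak{Z}\leq\Hn(K)\leq\|V\|(M)\leq\mathfrak{M}\leq\mathfrak{Z}.$$
Thus $V$ has multiplicity one and $K$ is an area minimizer in $\rho$. If $p$ is odd, this is case (iii). If $p=2$, then $K$ is smooth, embedded and stable. It is connected because its area is at most $\A$. This is case (i).

If $K$ is not essential, then $V$ is a minimal partition by Lemma \ref{dicho}. If some union of chambers has perimeter at least $\A$, Proposition \ref{embedded} gives case (i). Otherwise $K$ contains the interface of a balanced triple, so
$$\mathfrak{Y}\leq\Hn(K)\leq\|V\|(M)\leq\mathfrak{M}\leq\mathfrak{Y}.$$
Thus $V$ has multiplicity one and $K$ is the interface of a balanced triple of area $\mathfrak{Y}$. By Proposition \ref{triple} (i), this is case (ii).

Plateau's laws now follow from Theorem \ref{plateau}.
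\end{proof}

\section{Minimal cycles in manifolds of positive Ricci curvature}\label{secricci}

The next lemma extends to all dimensions the instability of theta-graphs on convex surfaces, observed by Adelstein and Vargas Pallete \cite[Lemma 3.3]{AVP}. Piecewise constant normal variations of this kind are standard in the theory of bubble clusters; see \cite{MilN}.

\begin{lemma}\label{unstable}
If $\Ric>0$, no partition of $M$ into three nonempty sets minimizes area among all $L^1$-close partitions.
\end{lemma}

\begin{proof}
Suppose that $(A_1,A_2,A_3)$ does. Let $K$ be its interface and $Z$ the set given by Theorem \ref{plateau}. Then $K\setminus Z$ consists of smooth minimal sheets $\Sigma_{ij}$, separating $A_i$ from $A_j$, and of a smooth junction $\Gamma$, possibly empty.

Let $\nu_{ij}$ be the unit normal of $\Sigma_{ij}$ pointing into $A_j$, and $\mu_{ij}$ its outward conormal along $\Gamma$. In each normal plane of $\Gamma$,
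$$\nu_{12}+\nu_{23}+\nu_{31}=0,\qquad\mu_{12}+\mu_{23}+\mu_{31}=0.$$
Let $\Pi=\{a\in\mathbb{R}^3:a_1+a_2+a_3=0\}$. At each point of $\Gamma$ there is then a linear isometry $J$ from $\Pi$ onto the normal plane with $\langle Ja,\nu_{ij}\rangle=(a_i-a_j)/\sqrt2$.

Let $\eta\in C^\infty(M)$ vanish near $Z$, and let $a\in\Pi$. Choose a vector field $X$ along $K$ which vanishes near $Z$, is smooth on each sheet up to $\Gamma$, equals $\eta Ja$ on $\Gamma$, and has normal component
$$f=\eta\,(a_i-a_j)/\sqrt2\quad\text{on }\Sigma_{ij}.$$
It extends to a Lipschitz vector field on $M$. For small $t$, the map $x\mapsto\exp_x(tX)$ is a bi-Lipschitz homeomorphism. So the second derivatives at $t=0$ of the areas of the sheets have a nonnegative sum.

Consider one sheet $\Sigma$. Write $X=f\nu+T$ with $T$ tangent, and put $S=\nabla\nu$. By the Gauss and Codazzi equations, the second derivative of its area is
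$$\int_\Sigma|\nabla f|^2-(|S|^2+\Ric(\nu,\nu))f^2+\int_\Sigma\Div\big((\Div T)\,T-\nabla^\Sigma_TT-2fST\big).$$
Along $\Gamma$ we have $T=h\mu$, where $h=\langle X,\mu\rangle$. If $\vec H_\Gamma$ is the mean curvature vector of $\Gamma$, the last integral therefore equals
$$-\int_\Gamma h^2\langle\vec H_\Gamma,\mu\rangle+2fh\,\langle S\mu,\mu\rangle.$$

Now sum over an orthonormal basis of $\Pi$. On each sheet, $\sum f^2=\eta^2$ and $\sum|\nabla f|^2=|\nabla\eta|^2$. Along $\Gamma$, since $J$ is an isometry, $\sum h^2=\eta^2$ and $\sum fh=0$. The boundary term of a sheet becomes $-\int_\Gamma\eta^2\langle\vec H_\Gamma,\mu\rangle$. These terms cancel when we add the three sheets, because the conormals add up to zero. We obtain
$$\int_K\Ric(\nu,\nu)\,\eta^2\leq\int_K|\nabla\eta|^2.$$

We have $\mathcal{H}^{n-2}(Z)=0$, and $\Hn(K\cap B_r(x))\leq Cr^n$ by monotonicity. The usual cutoff functions thus give $\eta\to1$ in $L^2(K)$ with $\int_K|\nabla\eta|^2\to0$. This contradicts $\Ric>0$.
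\end{proof}

\begin{proof}[Proof of Theorem \ref{ricci}]
By Lemma \ref{unstable} and Proposition \ref{triple} (i), there is no balanced triple. Consider a minimal partition of area at most $\A$. By Proposition \ref{triple} (ii), some union of its chambers has perimeter at least $\A$. Proposition \ref{embedded} gives the first assertion.

By Myers's theorem, $H_1(M;\mathbb{Z})$ is finite. If it has no odd torsion, then $H^1(M;\mathbb{Z}_p)=0$ for odd $p$. So only case (i) of Theorem \ref{main} can occur, which gives the second assertion.
\end{proof}

\begin{remark}
The hypothesis on torsion is needed. Let $M$ be the quotient of the round $S^3\subset\mathbb{C}^2$ by the scalar action of $\mathbb{Z}_3$. The three hemispheres $\{(z,w):w^3\in[0,1]\}$ project to a minimal cycle with $G=\mathbb{Z}_3$ and area $2\pi$.

An embedded minimal surface in $M$ lifts to one in $S^3$ which is not an equator. The lift has area at least $2\pi^2$, by the theorem of Marques and Neves \cite{MNWillmore}. So $\A\geq2\pi^2/3>2\pi$. By Theorem \ref{ricci}, the least area minimal cycles of $M$ are of type (iii).
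\end{remark}

\section{The sharp comparison with smooth hypersurfaces}\label{secsharp}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $K$ be the support of an admissible varifold, and suppose that $2\Hn(K)<\A$. By (\ref{mink}) and Proposition \ref{barrier}, the sets $\{d>t_j\}$ are small for large $j$. They converge to $M$ with perimeters bounded away from $\A$. This contradicts Lemma \ref{classes} (ii), and proves the last assertion.

Next let $K$ be the support of a minimal partition with $\Hn(K)<\A$. By Proposition \ref{triple} (ii), it contains the interface of a balanced triple. Order the triple so that $P(A_1)\leq P(A_2)\leq P(A_3)$. The set $A_1\cup A_2$ is the complement of $A_3$, so it is large. By Lemma \ref{classes} (iii),
$$\A\leq P(A_1)+P(A_2)\leq\tfrac23\big(P(A_1)+P(A_2)+P(A_3)\big)\leq\tfrac43\Hn(K).$$

It remains to show that $\frac34$ is optimal. Fix a small $\delta>0$. Below, $C$ denotes constants that depend only on $n$.

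\emph{Construction.} Take a hyperbolic pair of pants whose three geodesic boundary curves have the same very large length. Rescale it so that this length is $2$. The points equidistant from two boundary curves form a theta-graph. Before rescaling, this graph stays within a bounded distance of the boundary. So we may assume that its three edges have length at most $1+\delta$.

Attach to each boundary curve a flat cylinder of length $L$, with $L$ large depending on $\delta$. We call the result the \emph{model surface}. On each cylinder and a collar next to it, the metric has the form $dt^2+\varphi(t)^2d\theta^2$, where $\varphi$ is convex and equals $1$ on $[-L,0]$.

Modify $\varphi$, by a factor within $\delta$ of $1$, so that it becomes smooth and convex with $\varphi'>0$. Then extend it to $t<-L$, still with $\varphi'>0$, so that each cylinder closes up with a smooth cap. We obtain a sphere $\mathcal{S}$. Let $\mathbb{T}=\mathbb{R}^{n-1}/\mathbb{Z}^{n-1}$ and $M=\mathcal{S}\times\mathbb{T}$.

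\emph{Step 1: a connected embedded minimal hypersurface $\Sigma\subset M$ of area less than $4$ separates $M$ and is unstable.} First, $\mathcal{S}$ has no simple closed geodesic of length less than $4$. If such a geodesic met a cap, it would stay in $\{t<0\}$. There the circles $\{t=\mathrm{const}\}$ are strictly convex, so $t$ has no local maximum along a geodesic. If it avoided the caps, it would bound a disc, or cobound an annulus with a circle $\{t=-L\}$, in a region of nonpositive curvature. Both contradict the Gauss--Bonnet formula, since $\varphi'(-L)>0$.

Consider the projection of $M$ that forgets one circle factor of $\mathbb{T}$. It cannot map $\Sigma$ onto its target, whose volume is greater than $4$. So $\Sigma$ has even intersection number with each circle factor. These circles generate $H_1(M;\mathbb{Z})$, so $\Sigma$ separates.

Suppose that $\Sigma$ is stable. The normal component of the unit field along a circle factor is a Jacobi field, so it vanishes identically or nowhere. If it vanished nowhere, the corresponding projection of $\Sigma$ would be a local diffeomorphism, hence onto. So $\Sigma=\gamma\times\mathbb{T}$ for a simple closed geodesic $\gamma$, which we have excluded.

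\emph{Step 2: a lower bound for the perimeter.} For $E\subset M$, let $f_1,f_2,f_3$ be the proportions that $E$ occupies in the products of the three cylinders with $\mathbb{T}$. Let $m(E)$ be their median. We claim that
\begin{equation}\label{median}
\tfrac13\leq m(E)\leq\tfrac23\quad\Longrightarrow\quad P(E)\geq4-C\delta.
\end{equation}
We may compute in the model surface times $\mathbb{T}$, and assume that $P(E)\leq5$ and $f_1\leq f_2\leq f_3$.

Each section $\{t=\mathrm{const}\}$ is a flat torus of volume $2$. We apply the coarea formula and the isoperimetric inequality of this torus. They show that, for $t$ outside a set of measure $C/\delta$, the set $E$ fills a volume either less than $\delta$ or more than $2-\delta$ of the section. Call such a section \emph{empty} or \emph{full}. For $L$ large, the first cylinder has an empty section, the third has a full one, and the second has one of each kind.

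Between the two sections of the second cylinder, $E$ has perimeter at least $2-2\delta$. Now consider the disjoint region bounded by the inner of these two sections and by the sections chosen in the other two cylinders. Extend $E$ from this region by filling in the ends behind full sections and leaving the other ends empty. This adds at most $3\delta$ to the perimeter.

For almost every $y\in\mathbb{T}$, the boundary of the slice of the new set over $y$ separates one end of the model surface from the other two. It therefore contains a noncontractible simple closed curve. Such a curve is homotopic to a boundary geodesic of the pair of pants, so it has length at least $2$. Hence $E$ has perimeter at least $2-3\delta$ in this region, and (\ref{median}) follows.

\emph{Step 3: conclusion.} Put $a=4-C\delta$, as in (\ref{median}). The function $m$ is continuous in $L^1$. So a set with $m=0$ and a set with $m=1$ are never related by $\sim_a$.

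Suppose that $\A<a$, and let $\Sigma$ be a least area minimal hypersurface. By Step 1 it bounds a set $U$ and is unstable. Moving it along a first eigenfunction of the Jacobi operator gives a path of sets with perimeter at most $\A$. This path goes from a subset of $U$ to a set containing $U$, both of perimeter less than $\A$. By Corollary \ref{subsets}, the first is small and the second is large. So $\varnothing\sim_aM$, a contradiction. Hence $\A\geq a$.

The theta-graph times $\mathbb{T}$ cuts $M$ into three sets, each with $m=0$ and perimeter at most $2+C\delta$. By Lemma \ref{classes}, applied at the level $a$, they are small. They form a balanced triple of area at most $3+C\delta$. By Proposition \ref{triple} (i), $M$ contains a minimal partition of area at most
$$3+C\delta\leq\big(\tfrac34+C\delta\big)\A.\qedhere$$
\end{proof}

In this example an essential set meets every circle parallel to some factor of $\mathbb{T}$, so it has area greater than $4$. The least area minimal cycles are therefore of type (ii).

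\section{Appendix}

We prove the three claims used above. Embed $M$ isometrically in $\mathbb{R}^N$. The letter $C$ now denotes constants depending only on $M$.

Claims 1 and 2 rest on one construction. Let $|E\triangle F|\leq\delta$ and let $r>0$ be small. A grid of cubes of side $r$ cuts $M$ into relatively open cells $Q_1,\dots,Q_k$, each contained in a ball of radius $Cr$. Let $W$ be the complement of their union. Write $E^{(1)}$ for the set of points of density one of $E$. By the coarea formula, we can translate the grid so that
$$\Hn\big(W\cap(\partial^*E\cup\partial^*F)\big)=0,\qquad\Hn\big(W\cap(E^{(1)}\triangle F^{(1)})\big)\leq N\delta/r.$$

Number the cells so that $b_i=P(F;Q_i)-P(E;Q_i)$ is nondecreasing in $i$. Then
$$b_1+\dots+b_j\leq\max\{0,P(F)-P(E)\}\quad\text{for all }j.$$
Let $G_j$ agree with $F$ on $Q_1\cup\dots\cup Q_j$ and with $E$ elsewhere, so that $G_0=E$ and $G_k=F$. Up to a null set, the reduced boundaries of $G_j$ and of $G_j\triangle G_{j-1}$ meet $W$ only inside $E^{(1)}\triangle F^{(1)}$. Therefore
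\begin{align}
P(G_j)&\leq\max\{P(E),P(F)\}+N\delta/r,\label{g1}\\
|G_j\triangle G_{j-1}|&\leq Cr^{n+1},\label{g2}\\
P(G_j\triangle G_{j-1})&\leq P(E;Q_j)+P(F;Q_j)+N\delta/r.\label{g3}
\end{align}

\begin{proof}[Proof of Claim 1]
Choose $r$ so that the right side of (\ref{g2}) is $\delta/2$. We obtain a $\delta/2$-chain from $E$ to $F$. By (\ref{g1}), its perimeters exceed $\max\{P(E),P(F)\}$ by at most $C\delta^{n/(n+1)}$. Apply the same construction to each pair of consecutive terms, and repeat. After $l$ rounds we have a $2^{-l}\delta$-chain, and the total excess is at most
$$C\sum_{i\geq0}(2^{-i}\delta)^{n/(n+1)}=C_0\delta^{n/(n+1)}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Claim 2]
Let $a'<a$ be as in the definition of $\sim_a$, and let $(E_i)$ be an $\epsilon$-chain from $\varnothing$ to $M$ in $\{P\leq a'\}$. Replace each $E_i$ by a minimizer $F_i$ of
$$F\mapsto P(F)+\epsilon^{-1}|F\triangle E_i|.$$
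The two endpoints do not change. We have $P(F_i)\leq a'$ and $|F_i\triangle F_{i+1}|\leq(2a'+1)\epsilon$. Comparing $F_i$ with $F_i\setminus B_s(x)$ gives
$$P(F_i;B_s(x))\leq Cs^n+C\epsilon^{-1}s^{n+1}.$$

Now interpolate between $F_i$ and $F_{i+1}$, with $\delta=(2a'+1)\epsilon$ and $r=\sqrt\epsilon$. Since $n\geq2$, the right sides of (\ref{g2}) and (\ref{g3}) tend to zero with $\epsilon$, uniformly along the chain. By (\ref{g1}), the perimeters are at most $a'+o(1)$. Theorem \ref{AP} gives $\A\leq a'<a$.
\end{proof}

\begin{proof}[Proof of Claim 3]
We first show that, in the sense of distributions,
\begin{equation}\label{lap}
\Delta d\leq\kappa d\quad\text{on }M\setminus K.
\end{equation}
Comparisons of this kind for singular minimal hypersurfaces go back to Ilmanen \cite{Ilm}. The function $d$ is locally semiconcave on $M\setminus K$, so the singular part of $\Delta d$ is nonpositive. It suffices to prove $\Delta\phi(x)\leq\kappa d(x)$ whenever a smooth function $\phi$ touches $d$ from below at a point $x\notin K$ where $d$ is differentiable.

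Put $s=d(x)$. Let $\gamma:[0,s]\to M$ be a unit speed geodesic from a nearest point $y\in K$ to $x$, so that $\nabla\phi(x)=\gamma'(s)$. Write a small vector $v\in T_yM$ as $v^\perp+v_0\gamma'(0)$, and extend $v^\perp$ by parallel transport along $\gamma$. Consider the curve
$$\sigma_v(r)=\exp_{\gamma(r)}\big(v^\perp(r)+(1-r/s)\,v_0\,\gamma'(r)\big),\qquad0\leq r\leq s.$$
Near $y$, define $\psi(\exp_yv)=\phi(\sigma_v(s))-\operatorname{length}(\sigma_v)$.

If $\exp_yv\in K$, then $\phi(\sigma_v(s))\leq d(\sigma_v(s))\leq\operatorname{length}(\sigma_v)$. So $\psi\leq0$ on $K$ near $y$, while $\psi(y)=0$ and $\nabla\psi(y)=\gamma'(0)$. By the maximum principle \cite{SW}, \cite[Theorem 1]{White}, the support of a stationary varifold cannot touch a strictly mean convex boundary from inside. Hence the trace of $\nabla^2\psi(y)$ on $\gamma'(0)^\perp$ is nonpositive. By the second variation formula for length, this reads
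$$\tr_{\gamma'(s)^\perp}\nabla^2\phi(x)+\int_0^s\Ric(\gamma',\gamma')\leq0.$$
Also $\phi(\gamma(r))\leq r$ near $r=s$, with equality at $s$, so $\nabla^2\phi(\gamma'(s),\gamma'(s))\leq0$. Adding the two inequalities proves (\ref{lap}).

Now let $s,h>0$. Let $\chi$ be the function of $d$ that equals $1$ on $\{d\leq s\}$, vanishes on $\{d\geq s+h\}$, and is affine in between. Test (\ref{lap}) with $w\chi$, where $w\geq0$ is smooth with compact support in $M\setminus K$. Since $|\nabla d|=1$ almost everywhere,
$$\frac1h\int_{\{s<d<s+h\}}w\leq\int\chi|\nabla w|+\kappa(s+h)\int\chi w.$$
Let $w$ converge strictly in $BV$ to $1_F$. We get
$$\frac1h\big|F\cap\{s<d<s+h\}\big|\leq\int\chi\,|D1_F|+\kappa(s+h)\big|F\cap\{d<s+h\}\big|.$$

The total variation of $(1-\chi)1_F$ is at most $\int(1-\chi)|D1_F|$ plus the left side of this inequality. It is therefore at most $P(F)+\kappa(s+h)|F\cap\{d<s+h\}|$. As $h\to0$, the function $(1-\chi)1_F$ converges to the indicator function of $F\cap\{d>s\}$. The claim follows by lower semicontinuity.
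\end{proof}

\begin{thebibliography}{99}

\bibitem{AVP} I. Adelstein and F. Vargas Pallete, \emph{The length of the shortest closed geodesic on positively curved 2-spheres}, arXiv:2006.04849.

\bibitem{All} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972).

\bibitem{Alm} F. J. Almgren, \emph{Existence and regularity almost everywhere of solutions to elliptic variational problems with constraints}, Mem. Amer. Math. Soc. 165 (1976).

\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{CC} E. Calabi and J. Cao, \emph{Simple closed geodesics on convex surfaces}, J. Differential Geom. 36 (1992).

\bibitem{ChZ} D. R. Cheng and X. Zhou, \emph{Existence of classical minimal surfaces in 4 and 5-manifolds}, arXiv:2606.24754.

\bibitem{CES} M. Colombo, N. Edelen and L. Spolaor, \emph{The singular set of minimal surfaces near polyhedral cones}, J. Differential Geom. 120 (2022).

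\bibitem{DHLS} C. De Lellis, J. Hirsch, Z. Lihn and L. Spolaor, \emph{Stationary varifolds with singularities II}, arXiv:2609.20647.

\bibitem{FG} R. Finn and D. Gilbarg, \emph{Asymptotic behavior and uniqueness of plane subsonic flows}, Comm. Pure Appl. Math. 10 (1957).

\bibitem{Ilm} T. Ilmanen, \emph{A strong maximum principle for singular minimal hypersurfaces}, Calc. Var. Partial Differential Equations 4 (1996).

\bibitem{KNS} D. Kinderlehrer, L. Nirenberg and J. Spruck, \emph{Regularity in elliptic free boundary problems I}, J. Analyse Math. 34 (1978).

\bibitem{MNrigid} F. C. Marques and A. Neves, \emph{Rigidity of min-max minimal spheres in three-manifolds}, Duke Math. J. 161 (2012).

\bibitem{MNWillmore} F. C. Marques and A. Neves, \emph{Min-max theory and the Willmore conjecture}, Ann. of Math. 179 (2014).

\bibitem{MNinf} F. C. Marques and A. Neves, \emph{Existence of infinitely many minimal hypersurfaces in positive Ricci curvature}, Invent. Math. 209 (2017).

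\bibitem{MR} L. Mazet and H. Rosenberg, \emph{Minimal hypersurfaces of least area}, J. Differential Geom. 106 (2017).

\bibitem{MilN} E. Milman and J. Neeman, \emph{The structure of isoperimetric bubbles on $\mathbb{R}^n$ and $\mathbb{S}^n$}, Acta Math. 234 (2025).

\bibitem{NR} A. Nabutovsky and R. Rotman, \emph{The length of the shortest closed geodesic on a 2-dimensional sphere}, Int. Math. Res. Not. (2002).

\bibitem{OAI} OpenAI, \emph{A codimension-one bound for the singular set of a stationary integral varifold}, preprint (2026), github.com/openai/math.

\bibitem{Pitts} J. T. Pitts, \emph{Existence and regularity of minimal surfaces on Riemannian manifolds}, Princeton University Press, 1981.

\bibitem{RS} N. Robertson and P. D. Seymour, \emph{Graph minors X. Obstructions to tree-decomposition}, J. Combin. Theory Ser. B 52 (1991).

\bibitem{Sab} S. Sabourau, \emph{Filling radius and short closed geodesics of the 2-sphere}, Bull. Soc. Math. France 132 (2004).

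\bibitem{SS} R. Schoen and L. Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. 34 (1981).

\bibitem{SW} B. Solomon and B. White, \emph{A strong maximum principle for varifolds that are stationary with respect to even parametric elliptic functionals}, Indiana Univ. Math. J. 38 (1989).

\bibitem{Song} A. Song, \emph{Embeddedness of least area minimal hypersurfaces}, J. Differential Geom. 110 (2018).

\bibitem{Tay} J. E. Taylor, \emph{The structure of singularities in soap-bubble-like and soap-film-like minimal surfaces}, Ann. of Math. 103 (1976).

\bibitem{White} B. White, \emph{The maximum principle for minimal varieties of arbitrary codimension}, Comm. Anal. Geom. 18 (2010).

\bibitem{Wic} N. Wickramasekera, \emph{A general regularity theory for stable codimension 1 integral varifolds}, Ann. of Math. 179 (2014).

\bibitem{Zhou} X. Zhou, \emph{Min-max minimal hypersurface in $(M^{n+1},g)$ with $\Ric>0$ and $2\leq n\leq6$}, J. Differential Geom. 100 (2015).

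\bibitem{ZZ} X. Zhou and J. J. Zhu, \emph{Min-max theory for constant mean curvature hypersurfaces}, Invent. Math. 218 (2019).

\end{thebibliography}

\end{document}
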